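\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}

\begin{document}
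\title{On the Covering Exponent of Arithmetic Quantum Gates in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that arithmetic gate sets cover $\SU(n)$ with exponent strictly less than $2$, the value given by the Ramanujan conjecture. This is unconditional for $n\le3$, and so for the golden gates in $\PU(3)$. For larger $n$ we rely on the endoscopic classification for unitary groups.
\end{abstract}
\maketitle

\section{Introduction}

The integer solutions of
$$x_1^2+x_2^2+x_3^2+x_4^2=r^2$$
correspond to the matrices in $\SU(2)$ with entries in $r^{-1}\Z[i]$. When $r$ is a power of a fixed odd prime, these matrices are the short circuits in a universal set of quantum gates, and the largest ball which avoids them governs the worst-case cost of approximating a unitary operator. Sarnak \cite{Sarnak} measures this ball by a \emph{covering exponent}, which would equal $1$ for perfectly spread points. He shows that it lies between $\frac43$ and $2$, and the lower bound is expected to be the truth.

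The upper bound $2$ comes from the Ramanujan conjecture, and Sardari \cite{Sardari} reached the same value with the circle method. Browning--Kumaraswamy--Steiner \cite{BKS} deduced the value $\frac43$ from a twisted Linnik--Selberg conjecture on sums of Kloosterman sums. Steiner \cite{Steiner} proved estimates towards that conjecture, but found that they do not reach the range needed to improve on $2$.

The same barrier appears in higher rank. An optimal spectral gap gives the exponent $1$ for almost all targets and twice that for all targets; see Ghosh--Gorodnik--Nevo \cite{GGN} and Parzanchevski--Sarnak \cite{PS}. In this way the exponent $2$ arises in the work of Evra--Parzanchevski \cite{EP} on $\PU(3)$ and, with a density theorem replacing the Ramanujan conjecture, in that of Dalal--Evra--Parzanchevski \cite{DEP} on $\PU(4)$ and $\PU(8)$. We know of no published improvement on $2$ in these dimensions. In this paper we break the barrier in all dimensions at once, without using Kloosterman sums.

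Let $F$ be a totally real field and $E$ a CM quadratic extension of $F$. Fix an embedding $E\subset\C$ and let $v_0$ be the place of $F$ below it. Let $n\ge2$, let $H\in\GL_n(E)$ be Hermitian and totally positive definite, and put $g^*=H^{-1}\overline g^{\,t}H$. Let $G$ be the unitary group $\{g^*g=1\}$ over $F$, and $G'$ its subgroup of determinant $1$. We write $\U(n)$ and $\SU(n)$ for their points over $F_{v_0}$, and $\|\cdot\|$ for the operator norm attached to $H$. Let $\fp$ be a prime of $F$ such that
\begin{equation}\label{eq:standing}
\fp\text{ is unramified in $E$ and }H\in\GL_n(\cO_{E,\fp}),\quad\text{or}\quad n=2\text{ and $G'$ is isotropic at }\fp .
\end{equation}
Here $\cO_{E,v}=\cO_E\otimes\cO_{F,v}$. Finally let $K=\prod_vK_v$ be an open subgroup of $\prod_{v<\infty}G(F_v)\cap \GL_n(\cO_{E,v})$, with $K_\fp$ equal to the whole factor at $\fp$. The gate group and its circuits of depth $k$ are
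$$\Gamma=\{\gamma\in G'(F):\gamma\in K_v\text{ for all finite }v\neq\fp\},\qquad \Gamma_k=\Gamma\cap M_n(\fp^{-k}\cO_E).$$
Throughout we write
$$r=(\Nm\fp)^k,\qquad N=\lfloor n^2/2\rfloor,\qquad D=n^2-1,$$
and all constants may depend on $F,E,H,K,\fp$. As $\Gamma$ is a cocompact lattice in $G'(F_\fp)$, the Cartan decomposition gives $|\Gamma_k|\asymp r^N$. If $\eps_k$ is the covering radius of $\Gamma_k$ in $\SU(n)$, the covering exponent is
$$\kappa(\Gamma)=\limsup_{k\to\infty}\frac{\log|\Gamma_k|}{D\log(1/\eps_k)}.$$

\begin{thm}\label{thm:1}
There is a $\delta>0$ such that
$$\kappa(\Gamma)\le2-\delta .$$
If $n\ge3$, then also $\kappa(\Gamma)\ge 3N/D\ge\frac32$.
\end{thm}

We should be precise about the inputs. The upper bound uses the classification of automorphic representations of $G$, in the form of Proposition \ref{prop:class}. For $n\le3$ this is due to Rogawski and Theorem \ref{thm:1} is unconditional. For $n\ge4$ it rests on the work of Mok and its sequels, and our theorem inherits their dependence on the twisted weighted fundamental lemma (see \cite{AGIKMS}). We assume neither class number one nor the naive Ramanujan conjecture, which fails for these groups. Our $\delta$ is small and we have not computed it. In particular the exact value of $\kappa(\Gamma)$ remains open, as does the twisted Linnik--Selberg conjecture.

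In terms of circuits we obtain, for example, the following.

\begin{cor}\label{cor:2}
Let $p$ be an odd prime and let $S_p\subset\PU(3)$ be the gate set of \cite{EP}. There is a $\delta>0$ such that, for small $\eps$, every element of $\PU(3)$ lies within $\eps$ of a word in $S_p$ of length at most
$$(8-\delta)\log_p(1/\eps)\ \text{ if }p\equiv1\ (4),\qquad(4-\delta)\log_p(1/\eps)\ \text{ if }p\equiv3\ (4).$$
\end{cor}

The idea is that the error in counting points of $\Gamma_k$ near a target $\xi$ comes from an operator which commutes with the Hecke operators at all other primes. A large error at $\xi$ therefore forces errors at many points $\alpha\xi\beta^{-1}$ with $\alpha,\beta$ rational. This contradicts the mean square bound unless these points collide. The Hecke relation we use is the $\GL_n$ form of the amplifier of Iwaniec--Sarnak \cite{IS}. For $n=2$, related averages have been studied through theta functions in \cite{KNS}. Collisions force $\xi$ to be close to a rational point of small height, a dichotomy familiar from the sup-norm problem \cite{BM}. Near such points we give up spectral theory and construct a gate from its characteristic polynomial, using trace forms as in \cite{Bayer,GM}.

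\section{Automorphic Forms on Unitary Groups}

Here we fix notation and collect the spectral facts that we need.

Let $\A$ be the adeles of $F$. Give $\U(n)$ and $K$ volume $1$, and write $|A|$ for the volume of $A\subset G(\A_f)$. Put
$$\mathcal H=L^2\bigl(G(F)\backslash(\U(n)\times G(\A_f))/K\bigr),$$
with right convolution denoted by $R$. The quotient is a finite union of $\U(n)$-orbits. An automorphic representation $\pi$ which contributes to $\mathcal H$ is trivial at the infinite places other than $v_0$, and $\pi_{v_0}=V_\lambda$ for a highest weight $\lambda\in\Z^n$. Let $\varrho=(\frac{n-1}2,\dots,\frac{1-n}2)$.

For $\tau$ cuspidal on $\GL_T(\A_E)$, the symbol $\tau[d]$ stands for the sum of the $\tau|\det|^j$ with $j=\frac{d-1}2,\frac{d-3}2,\dots,\frac{1-d}2$. By the \emph{infinitesimal parameter} we mean the infinitesimal character at an infinite place and the extended cuspidal support at a finite place. For a spherical representation the latter is its Satake parameter.

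\begin{prop}[Endoscopic classification]\label{prop:class}\leavevmode
\begin{enumerate}[(i)]
\item An automorphic representation $\pi$ of $G$ has multiplicity $m(\pi)\ll1$. It has a parameter $\psi=\boxplus_i\tau_i[d_i]$, with $\tau_i$ conjugate self-dual cuspidal on $\GL_{T_i}(\A_E)$ and $\sum T_id_i=n$, such that $\pi_v$ and $\psi_v$ have the same infinitesimal parameter for all $v$. The $\tau_i$ are unramified wherever $\pi$ is. If all $d_i=1$, then $\pi_v$ lies in the $L$-packet of $\psi_v$.
\item A conjugate self-dual cuspidal representation of $\GL_T(\A_E)$ with $T\le n$, twisted if necessary by a fixed character, is at every place the base change of a discrete automorphic representation of the quasi-split group $\U(T)$. The latter may be taken unramified wherever the data are.
\item For these groups and a fixed finite place, a set of irreducible representations has bounded level if and only if its infinitesimal parameters have bounded conductor. In such a set, $O(1)$ representations share any one infinitesimal parameter.
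\end{enumerate}
\end{prop}
\begin{proof}
For $n\le3$ see \cite{Rog}. In general see \cite{Mok} for quasi-split groups, \cite{KMSW,CZ} for inner forms (the second of these treats all parameters when the Witt index is at most one), and \cite{Moeglin} for the local packets.
\end{proof}

The multiset $\{(T_i,d_i)\}$ is called the \emph{shape} of $\pi$. Each $\tau_i$ is regular algebraic up to a twist, and so is tempered at all finite places by Caraiani \cite{Caraiani}. Thus $\pi_\fp$ is tempered if all $d_i=1$. If the shape is $\{(1,n)\}$, then $\pi_v$ is a character at some split place, and strong approximation shows that $\pi=\chi\circ\det$.

\begin{lem}\label{lem:count}
For $L\ge1$, the representations of a given shape with $|\lambda|\le L$ span a subspace of $\mathcal H$ of dimension $O(L^a)$, where
$$a=\tfrac12\sum_iT_i(T_i+1)+\tfrac12\Bigl(n^2-\sum_iT_id_i^2\Bigr).$$
\end{lem}
\begin{proof}
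The entries of $\lambda+\varrho$ split into strings of consecutive numbers, $T_i$ of them of length $d_i$, whose centres form the infinitesimal character of $\tau_i$. Hence there are $O(L^{\sum T_i})$ possible $\lambda$, and Weyl's formula gives $\dim V_\lambda\ll L^{(n^2-\sum T_id_i^2)/2}$.

Fix $\lambda$. There are $O(1)$ choices for the infinitesimal characters of $\tau_i$, and its conductor is bounded by (i) and (iii). By (ii) and (iii), $\tau_i$ descends to a representation of $\U(T_i)$ of bounded level which is in the discrete series at infinity. This representation is cuspidal \cite{Wallach}. It therefore contributes \cite{Borel} to the cohomology of a fixed arithmetic quotient, with coefficients of dimension $O(L^{T_i(T_i-1)/2})$. That quotient has the homotopy type of a finite complex, so there are $O(L^{T_i(T_i-1)/2})$ choices for $\tau_i$.

Finally, $\psi$ determines $\pi_v$ at the infinite and the unramified places, and leaves $O(1)$ choices at the others. We have $m(\pi)\dim\pi_f^K\ll1$ by (i) and uniform admissibility \cite{Bernstein}. Multiplying these bounds gives the claim.
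\end{proof}

Let $B=B_\fp\prod_{v\ne\fp}K_v$, where $B_\fp$ consists of the elements of $K_\fp G'(F_\fp)$ with entries in $\fp^{-k}\cO_{E,\fp}$. Then $B=KBK=B^{-1}$ and $|B|\asymp r^N$. If $\pi_\fp$ is tempered, the matrix coefficients of its $K_\fp$-fixed unit vectors are $O(\Xi)$, where $\Xi$ is the Harish-Chandra function \cite{CHH}. Hence
\begin{equation}\label{eq:temp}
\|\pi(1_B)\|\ll k^{O(1)}r^{N/2}.
\end{equation}
For $n\ge3$ the group $K_\fp$ is hyperspecial, and for any shape we have
\begin{equation}\label{eq:nontemp}
\|\pi(1_B)\|\ll k^{O(1)}r^{N/2+e},\qquad e=\sum_iT_i\lfloor d_i^2/4\rfloor .
\end{equation}
Indeed, the real part $\nu$ of the Satake parameter consists of the strings $\frac{d_i-1}2,\dots,\frac{1-d_i}2$, each taken $T_i$ times. Arrange it in decreasing order. By the standard bound for spherical functions \cite{Macdonald}, the double coset of a dominant cocharacter $m\in[-k,k]^n$ contributes at most $k^{O(1)}(\Nm\fp)^{\langle\varrho+\nu,m\rangle}$. It remains to note that $\sum|\varrho_j|=N/2$ and $\sum|\nu_j|=e$.

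We also need strong approximation with a polynomial bound.

\begin{lem}\label{lem:sa}
Let $g\in G'(\A)$ and let $J\ge2$ be an integer. There is an $h\in G'(F)$ such that $u=hg$ has the following properties: $\|u_{v_0}-1\|\le1/J$; for finite $v\ne\fp$ we have $u_v\in K_v$ and $u_v\equiv1\bmod J$; and $u_\fp^{\pm1}$ has entries in $\fp^{-j}\cO_{E,\fp}$, where $(\Nm\fp)^j\le J^{O(1)}$.
\end{lem}
\begin{proof}
By property $(\tau)$ (see \cite{Clozel} and \cite[\S4]{EMMV}) there is a $\sigma>0$ such that
$$\langle R(t)f_1,f_2\rangle\ll\|t\|_\fp^{-\sigma}\|f_1\|_2\|f_2\|_2$$
for all $t\in G'(F_\fp)$ and all $K_\fp\cap G'$-invariant $f_1,f_2\in L^2(G'(F)\backslash G'(\A))$ of mean zero. Let $\Omega$ be the set of $u\in G'(\A)$ with $\|u_{v_0}-1\|\le1/(2J)$, $u_f\in K$, and $u_v\equiv1\bmod J$ for finite $v\ne\fp$. Finite subgroups of $\GL_n(E)$ have bounded order, so the images of $\Omega$ and $g\Omega$ in the quotient have measure at least $J^{-O(1)}$. Applying the estimate to their indicator functions, less their means, we find $t$ with $\|t\|_\fp\le J^{O(1)}$ such that $G(F)'g\Omega t$ meets $\Omega$, where $G(F)'=G'(F)$. Thus $hg\in\Omega t^{-1}\Omega^{-1}$ for some $h\in G'(F)$.
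\end{proof}

\section{Proof of the Theorem}

Let $\eps>0$ be small. We write $U\lesssim V$ for $|U|\le(\log1/\eps)^{O(1)}V$.

An element or matrix $x$ over $E$ has \emph{size at most $Z$}, where $Z\ge2$, if all its conjugates are bounded by $Z$ and $Wx$ is integral for some positive integer $W\le Z$. Boundedly many field operations lead from size $Z$ to size $Z^{O(1)}$. In particular a non-zero element of size at most $Z$ has absolute value at least $Z^{-O(1)}$, which is Liouville's inequality. We call $\xi\in\SU(n)$ \emph{$Z$-rational} if there are $t\in\C$ and $X\in\GL_n(E)$ of size at most $Z$ such that
\begin{equation}\label{eq:rational}
X^*X\text{ is scalar}\quad\text{and}\quad\|X-t\xi\|\le Z\eps .
\end{equation}

Take a smooth, non-negative, symmetric class function on $\U(n)$ of mass $1$, obtained by rescaling a fixed bump to $\|g-1\|\le\eps/2$, and let $\phi$ be its convolution square. Then $\phi\ll\eps^{-n^2}$, and $\phi$ acts on $V_\lambda$ by a scalar satisfying
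$$0\le\widehat\phi(\lambda)\ll_A(1+\eps|\lambda|)^{-A}.$$
Let $\phi_j$ be the $j$-fold convolution of $\phi$, and consider
$$\mathcal N(\xi)=\sum_{\gamma\in G(F)\cap B}\phi_3(\xi^{-1}\gamma),\qquad\xi\in\SU(n).$$
The determinant of $\gamma\in G(F)\cap B$ is a root of unity in $E$. A contributing $\gamma$ has $\|\gamma-\xi\|\le3\eps$, so it has determinant $1$ and lies in $\Gamma_k$. We shall deduce Theorem \ref{thm:1} from the following two statements.

\begin{thm}\label{thm:count}
There is a constant $C_1\ge1$ with the following property. Let $\Lambda$ be sufficiently large, $\Lambda^{C_1}\eps\le1$ and $r\le\eps^{-4}$. If $\xi$ is not $\Lambda^{C_1}$-rational, then
$$\mathcal N(\xi)-\mathcal M\lesssim r^{N/2}\eps^{-n^2}\Lambda^{-1/2},$$
where $\mathcal M\gg r^N\eps^{-1}$ is independent of $\xi$.
\end{thm}

\begin{prop}\label{prop:rational}
There is a constant $C_2$ with the following property. If $\xi$ is $Z$-rational, $Z^{C_2}\eps\le1$ and $r\ge Z^{C_2}\eps^{-\min\{n,3\}}$, then some $\gamma\in\Gamma_k$ satisfies $\|\gamma-\xi\|\ll\eps$.
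\end{prop}

Let $\mathcal P$ be the set of primes $\fl$ of $F$ which split in $E$ and have $\Lambda<\Nm\fl\le2\Lambda$, so that $\#\mathcal P\gg\Lambda/\log\Lambda$. A prime of $E$ above $\fl$ identifies $G(F_\fl)$ with $\GL_n(F_\fl)$ and, as $\Lambda$ is large, $K_\fl$ with $\GL_n(\cO_{F,\fl})$. With $\varpi$ a uniformiser at $\fl$, put
$$A_\fl=K\diag(\varpi,1,\dots,1)K,\qquad A'_\fl=K\diag(\varpi,1,\dots,1,\varpi^{-1})K .$$
Then $|A_\fl|\asymp\Lambda^{n-1}$ and $|A_\fl'|\le|A_\fl|^2$. The hypothesis on $\xi$ enters only through the next lemma. We prove it, together with Proposition \ref{prop:rational}, in Section \ref{sec:dio}.

\begin{lem}\label{lem:returns}
For distinct $\fl,\fm\in\mathcal P$ let $\mathcal S=G(F)\cap A_\fm A_\fl^{-1}$ and
$$\mathcal R=\{\alpha\in\mathcal S:\|\xi^{-1}\alpha\xi-\beta\|\le4\eps\text{ for some }\beta\in\mathcal S\}.$$
If $C_1$ is large enough, then under the hypotheses of Theorem \ref{thm:count} we have $\#\mathcal R\ll\Lambda^{2n-3}$.
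\end{lem}

For $u=(g,x)\in\U(n)\times G(\A_f)$ let $e_u\in\mathcal H$ be the vector with $\langle\Phi,e_u\rangle=(R(\phi)\Phi)(u)$ for all $\Phi$. Unfolding gives
\begin{equation}\label{eq:unfold}
\langle e_{(g,x)},e_{(g',x')}\rangle=\sum_{\gamma\in G(F)\cap x'Kx^{-1}}\phi_2(g'^{-1}\gamma g),
\end{equation}
and likewise $\mathcal N(\xi)=\langle R(\phi)R(1_B)e_{(1,1)},e_{(\xi,1)}\rangle$. We decompose $\mathcal H$ into the span of the characters $\chi\circ\det$, the part which is tempered at $\fp$, and the rest. Accordingly
$$\mathcal N(\xi)=\mathcal M+\mathcal T+\mathcal E,$$
and we estimate the three terms in turn.

\subsection{The One-Dimensional Spectrum}
The characters $\chi\circ\det$ in $\mathcal H$ are trivial on $B$ and at $\xi$, so each contributes $\widehat\phi(\lambda)^3|B|\ge0$, times a fixed positive constant. Only finitely many elements of $E$ of norm $1$ lie in $\det K$. Hence every character $z\mapsto z^m$ of $\U(1)$, with $m$ divisible by a fixed integer, is the component at $v_0$ of such a $\chi$. We have $\widehat\phi(m,\dots,m)\ge\frac12$ when $\eps|m|$ is small, and so
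\begin{equation}\label{eq:main}
\mathcal M\gg r^N\eps^{-1}.
\end{equation}

\subsection{The Non-Tempered Spectrum}
We shall show that
\begin{equation}\label{eq:exc}
\mathcal E\lesssim r^{N/2}\eps^{1-n^2}.
\end{equation}
For $n=2$ we have $\mathcal E=0$, so let $n\ge3$. If $\Phi$ runs over an orthonormal basis of a finite-dimensional $\U(n)$-stable subspace $V\subset\mathcal H$, then $\sum|\Phi(u)|^2$ is constant on each of the finitely many orbits, and hence is $O(\dim V)$. By Cauchy--Schwarz, Lemma \ref{lem:count}, \eqref{eq:nontemp} and the decay of $\widehat\phi$, a shape contributes
$$\lesssim r^{N/2+e}\eps^{-a}\le r^{N/2}\eps^{-a-4e}.$$
As $a$ and $e$ are integers, it suffices to prove $a+4e<n^2$. With $n_i=T_id_i$ we have
$$2(n^2-a-4e)=\sum_iT_i(T_i-1)(d_i^2-1)-2\sum_{d_i\text{ even}}T_i+2\sum_{i<j}n_in_j .$$
An index $i$ contributes $-2$ to the first two sums if $T_i=1$ and $d_i$ is even. Otherwise its contribution is non-negative, and it is positive if $T_i,d_i\ge2$. If there are at least two indices, then $\sum_{i<j}n_in_j$ exceeds the number of even $d_i$. If there is only one, then $T_1,d_1\ge2$, because $\pi$ is neither a character nor tempered at $\fp$. In both cases the expression is positive, and \eqref{eq:exc} follows.

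\subsection{The Tempered Spectrum}
Our aim here is the bound
\begin{equation}\label{eq:tempered}
\mathcal T\lesssim r^{N/2}\eps^{-n^2}\Lambda^{-1/2}.
\end{equation}
Let $\mathbf T$ be $R(\phi)R(1_B)$ composed with the projection onto the tempered part. It commutes with $\U(n)$ and with the Hecke operators away from $\fp$. The Hilbert--Schmidt norm of $R(\phi)$ is $O(\eps^{-n^2/2})$, so \eqref{eq:temp} gives
\begin{equation}\label{eq:HS}
\|\mathbf T\|_{HS}\lesssim r^{N/2}\eps^{-n^2/2}.
\end{equation}
For $x,y\in G(\A_f)$ define an operator on $\mathcal H$ by
$$Q(x,y)\Phi=\int_{\U(n)}\langle\Phi,e_{(\xi h,x)}\rangle\,e_{(h,y)}\,dh .$$
Since $\mathbf T$ commutes with $\U(n)$, we have $\tr(\mathbf TQ(x,y))=\langle\mathbf Te_{(1,y)},e_{(\xi,x)}\rangle$. In particular $\mathcal T=\tr(\mathbf TQ(1,1))$. From \eqref{eq:unfold} we get
\begin{equation}\label{eq:gram}
\langle Q(x,y),Q(x',y')\rangle_{HS}=\sum_{\alpha\in G(F)\cap x'Kx^{-1}}\ \sum_{\beta\in G(F)\cap y'Ky^{-1}}\phi_4(\xi^{-1}\alpha\xi\beta^{-1}).
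\end{equation}

Two distinct lattices in $F_\fl^n$ have at most one common sublattice of index $\Nm\fl$, and they have one exactly when their relative position is $A'_\fl$. Thus
$$1_{A_\fl}*1_{A_\fl^{-1}}=|A_\fl|\,1_K+1_{A'_\fl}.$$
Write $S=R(1_{A_\fl})$, so that $S^*e_u=\sum_{x\in A_\fl/K}e_{ux}$. We have
$$\langle\mathbf TS^*e_{(1,1)},S^*e_{(\xi,1)}\rangle=\langle\mathbf Te_{(1,1)},SS^*e_{(\xi,1)}\rangle .$$
Expanding both sides, we find for every $\fl\in\mathcal P$ that
\begin{equation}\label{eq:amplify}
\mathcal T=\tr\bigl(\mathbf T(Q_\fl-Q'_\fl)\bigr),
\end{equation}
where
$$Q_\fl=\frac1{|A_\fl|}\sum_{x,y\in A_\fl/K}Q(x,y),\qquad Q'_\fl=\frac1{|A_\fl|}\sum_{x\in A'_\fl/K}Q(x,1).$$

We now show that these operators are nearly orthogonal as $\fl$ varies. All rational matrices below have size $\Lambda^{O(1)}$, so distinct ones are more than $8\eps$ apart if $C_1$ is large. The condition $\phi_4(\xi^{-1}\alpha\xi\beta^{-1})\ne0$ therefore defines a partial bijection between the $\alpha$ and the $\beta$. By \eqref{eq:gram},
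$$\langle Q_\fl,Q_\fm\rangle_{HS}=\frac1{|A_\fl||A_\fm|}\sum_{\alpha,\beta\in G(F)}w(\alpha)w(\beta)\phi_4(\xi^{-1}\alpha\xi\beta^{-1}),\qquad w=1_{A_\fm}*1_{A_\fl^{-1}} .$$
Each coset of $K$ contains $O(1)$ rational points. For $\fl=\fm$ the sum is thus $\ll\eps^{-n^2}\sum_\alpha w(\alpha)^2\ll\eps^{-n^2}|A_\fl|^2$. For $\fl\ne\fm$, the function $w$ is the indicator function of $A_\fm A_\fl^{-1}$, and the sum is $\ll\eps^{-n^2}\#\mathcal R$. Lemma \ref{lem:returns} now gives
\begin{equation}\label{eq:orth}
\langle Q_\fl,Q_\fm\rangle_{HS}\ll\eps^{-n^2}\bigl(1_{\fl=\fm}+\Lambda^{-1}\bigr).
\end{equation}
In $\langle Q'_\fl,Q'_\fm\rangle_{HS}$ the variable $\beta$ lies in the finite group $G(F)\cap K$, so $O(1)$ pairs $(\alpha,\beta)$ contribute. Their weight $(1_{A'_\fm}*1_{A'_\fl})(\alpha)$ is at most $1$ if $\fl\ne\fm$ and at most $|A_\fl|^2$ otherwise. Hence \eqref{eq:orth} holds for the $Q'_\fl$ too, and
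$$\Bigl\|\frac1{\#\mathcal P}\sum_{\fl\in\mathcal P}(Q_\fl-Q'_\fl)\Bigr\|_{HS}^2\lesssim\eps^{-n^2}\Lambda^{-1}.$$
We average \eqref{eq:amplify} over $\fl$ and apply Cauchy--Schwarz with \eqref{eq:HS}. This proves \eqref{eq:tempered}.

\subsection{Combining the estimates}
Theorem \ref{thm:count} follows from \eqref{eq:main}, \eqref{eq:exc} and \eqref{eq:tempered}.

To prove Theorem \ref{thm:1}, fix a small $c>0$. For large $k$ define $\eps$, $\Lambda$ and $Z$ by
$$r^{N/2}=\eps^{-D+c/3},\qquad\Lambda=\eps^{-c},\qquad Z=\Lambda^{C_1}.$$
Since $\min\{n,3\}<2D/N\le4$, the numerical hypotheses of Theorem \ref{thm:count} and Proposition \ref{prop:rational} hold when $c$ is small enough. If $\xi$ is $Z$-rational we use the proposition. If it is not, then $\mathcal N(\xi)/\mathcal M-1\lesssim\eps^{c/6}$, so $\mathcal N(\xi)>0$. Hence $\eps_k\ll\eps$, which gives $\kappa(\Gamma)\le2-2c/(3D)$.

For the lower bound let $n\ge3$, and let $\xi$ have eigenvalues $e^{2i\eta},e^{-i\eta},e^{-i\eta},1,\dots,1$ with $\eta>0$ small. Suppose that $\gamma\in\Gamma_k$ and $\|\gamma-\xi\|\le c'\eta$ for a small constant $c'$. The eigenangles $\theta_j$ of $\gamma$ sum to zero, so
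$$|\operatorname{Im}\tr\gamma|=\tfrac16\Bigl|\sum_j\theta_j^3\Bigr|+O(\eta^5)\asymp\eta^3 .$$
Thus $\tr\gamma-\overline{\tr\gamma}$ is a non-zero element of $\fp^{-k}\cO_E$ with bounded conjugates. Taking its norm gives $\eta^6\gg r^{-2}$. It follows that $\eps_k\gg r^{-1/3}$, that is $\kappa(\Gamma)\ge3N/D$.

For Corollary \ref{cor:2} take $E=\Q(i)$, $H=1$, and $K$ principal of level $4$. By \cite{EP}, the group generated by $S_p$ contains the image of $\Gamma$ and acts simply transitively on the hyperspecial vertices of the building at $p$. Word length is the distance in the building if $p\equiv1\ (4)$, and half of it if $p\equiv3\ (4)$. An element of $\Gamma_k$ moves the base vertex by at most $2k$, and Theorem \ref{thm:1} gives $\eps_k\ll p^{-k(1/4+\delta')}$ for some $\delta'>0$. The corollary follows.

\section{Diophantine estimates}\label{sec:dio}

It remains to prove Lemma \ref{lem:returns} and Proposition \ref{prop:rational}. Neither proof uses Proposition \ref{prop:class}.

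\begin{proof}[Proof of Lemma \ref{lem:returns}]
View $\alpha\in\mathcal S$ in $\GL_n(F_\fl)$. Then $\varpi\alpha$ is integral, and it reduces modulo $\fl$ to a matrix $x_\alpha y_\alpha^t$ of rank one. The line through $x_\alpha$ determines $\alpha K_\fl$, and the line through $y_\alpha$ determines $K_\fl\alpha$. Hence the number of $\alpha\in\mathcal S$ with $x_\alpha$ in a given proper subspace is $O(\Lambda^{n-2}|A_\fm|)=O(\Lambda^{2n-3})$, and the same holds for $y_\alpha$. Suppose that $\#\mathcal R$ exceeds twice this bound. We shall show that $\xi$ is $\Lambda^{O(1)}$-rational.

We claim that the products $\alpha\alpha'$ with $\alpha,\alpha'\in\mathcal R$ span $M_n(E)$. If not, a non-zero linear form vanishes on them. After scaling it and reducing modulo $\fl$, we obtain a non-zero bilinear form $f$ with
$$(y_\alpha^tx_{\alpha'})\,f(x_\alpha,y_{\alpha'})=0\qquad(\alpha,\alpha'\in\mathcal R).$$
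But we can choose $\alpha$ with $f(x_\alpha,\cdot)\ne0$, and then $\alpha'$ such that neither factor vanishes. This proves the claim.

We thus have a basis $w_i$ of $M_n(E)$ and matrices $w'_i\in M_n(E)$, all of size $\Lambda^{O(1)}$, such that $\|\xi^{-1}w_i\xi-w'_i\|\le8\eps$. The dual basis $w_i^\vee$ for the trace form has size $\Lambda^{O(1)}$, and $\sum_iw_i^\vee Uw_i=\tr(U)\cdot1$ for all $U\in M_n(\C)$. Choose a matrix unit $U_0$ such that $t=\tr(U_0\xi^{-1})$ has $|t|\asymp1$, and put
$$X=\sum_iw_i^\vee U_0w'_i=t\xi+O(\Lambda^{O(1)}\eps).$$
Then $X$ has size $\Lambda^{O(1)}$ and $X^*X=|t|^2+O(\Lambda^{O(1)}\eps)$. By Liouville's inequality $X^*X$ is a non-zero scalar if $C_1$ is large. Hence \eqref{eq:rational} holds with $Z=\Lambda^{C_1}$, contrary to the hypothesis.
\end{proof}

From now on $\xi$ and $X$ are as in \eqref{eq:rational}, and $Z^{C_2}\eps\le1$ with $C_2$ large. Put $Y=X^{-1}$, $\mu=Y^*Y\in F$ and $\Delta=\det Y$. Note that $\mu$ is totally positive and $\Delta\overline\Delta=\mu^n$. We seek our gate in the form $X\beta$, where $\beta$ is a rational point of
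$$\mathcal V=YG'=\{b:b^*b=\mu,\ \det b=\Delta\}.$$
The characteristic polynomial $P=\sum_j(-1)^ja_jx^{n-j}$ of a point of $\mathcal V$ satisfies $a_0=1$ and
\begin{equation}\label{eq:admissible}
x^n\overline P(\mu/x)=(-1)^n\overline\Delta P(x),\qquad\text{that is,}\qquad a_{n-j}=\Delta\overline{a_j}\mu^{-j}.
\end{equation}
We call such polynomials \emph{admissible}. They form an affine space over $F$. Its coordinates are the $a_j\in E$ with $1\le j<n/2$ and, for even $n$, the coefficient $a_{n/2}\in F\omega$, where $\omega\in\cO_E$ is non-zero of size $Z^{O(1)}$.

If $P$ is admissible and irreducible, the field $M=E[x]/(P)$ has an involution $*$ which extends conjugation on $E$ and sends $x$ to $\mu/x$. Let $M_0$ be its fixed field. For $\lambda\in M_0^\times$, multiplication by $x$ is a similitude with multiplier $\mu$ of the Hermitian form
$$h_\lambda(f,g)=\tr_{M/E}(\lambda f^*g).$$
We have $\det h_\lambda=\Nm_{M_0/F}(\lambda)\det h_1$. As $M=M_0E$, the quadratic characters are related by
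\begin{equation}\label{eq:chars}
\chi_{M/M_0}=\chi_{E/F}\circ\Nm_{M_0/F}.
\end{equation}

We first solve our problem at each place, with a common characteristic polynomial.

\begin{lem}\label{lem:local}
There are an irreducible admissible $P$, a prime $\fq\ne\fp$ of $F$, and points $b_v\in\mathcal V(F_v)$ with characteristic polynomial $P$ at all places $v$, such that the following hold.
\begin{enumerate}[(a)]
\item $\|Xb_{v_0}-\xi\|\ll\eps$.
\item $Xb_v\in K_v$ for all finite $v\ne\fp$.
\item $b_\fp$ has entries in $\fp^{-k_1}\cO_{E,\fp}$, where $(\Nm\fp)^{k_1}\le Z^{O(1)}\eps^{-\min\{n,3\}}$.
\item $\fq=\fQ\overline\fQ$ splits in $E$, and $\fQ$ is totally ramified in $M$. Moreover $X,H\in\GL_n(\cO_{E,\fq})$ and $K_\fq=G(F_\fq)\cap\GL_n(\cO_{E,\fq})$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\Gamma$ is dense in $\SU(n)$. It therefore has a fixed finite subset on which no non-zero polynomial function on $\SL_n(\C)$ of degree at most $n^2$ vanishes identically. Choose $\gamma_0$ in this subset such that $b=Y\gamma_0$ has distinct eigenvalues, and let $P_b$ be the characteristic polynomial of $b$. Choose a positive integer $W\le Z^{O(1)}$ which clears the denominators of $X^{\pm1}$, $H^{\pm1}$, $\mu^{\pm1}$, $b^{\pm1}$ and $P_b'(b)^{-1}$. We also take it divisible by $2n\Nm\fp$, the discriminant of $E$ and the level of $K$.

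\emph{Places $v\mid W$, $v\ne\fp$.} Let $P$ be admissible with $P\equiv P_b\bmod W^{4c}$ at $v$, where $c$ is a large constant. The algebra $E_v[b]$ is commutative and stable under $*$. Newton's iteration gives a root $b_v$ of $P$ in it with $b_v\equiv b\bmod W^{2c}$, and this is the only root congruent to $b$ modulo $W^c$. By \eqref{eq:admissible}, $\mu(b_v^*)^{-1}$ is another such root, so $b_v^*b_v=\mu$. The eigenvalues of $b_v$ are still distinct, so its characteristic polynomial is $P$. Finally $Xb_v\equiv\gamma_0\bmod W$, which gives (b).

\emph{Finite places $v\nmid W$.} Let $P$ be admissible and integral at $v$, and put $\mathcal A=\cO_{E,v}[x]/(P)$. The $\cO_{E,v}$-dual of $\mathcal A$ is free of rank one over $\mathcal A$, and it carries the semilinear involution $\theta\mapsto(f\mapsto\overline{\theta(f^*)})$. As $\cO_{E,v}/\cO_{F,v}$ is \'etale, the fixed part is an invertible module over the fixed ring of $\mathcal A$, which is semilocal. Hence the dual has a fixed generator $\theta$, and $\theta(f^*g)$ is a unimodular Hermitian form on $\mathcal A$. Over an unramified extension, all unimodular Hermitian lattices of rank $n$ are isometric \cite{Jac}. Multiplication by $x$ thus gives an integral $b_v\in\mathcal V(F_v)$, and (b) holds.

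\emph{The prime $\fq$.} Let $W_0$ be the radical of $W$. The normal closure of $E(\Delta^{1/n},\sqrt{W_0})$ over $\Q$ has bounded degree and is unramified outside $W$, so its discriminant is at most $W^{O(1)}$. The least rational prime $q$ which splits completely in it is bounded by a fixed power of the discriminant \cite{LMO}, and $q\nmid W$. Take $\fQ$ above $q$, and $z_1\in E_\fQ$ with $z_1^n=\Delta$. Admissible polynomials over $F_\fq$ correspond to monic polynomials over $E_\fQ$ with $a_n=\Delta$, so we may impose
$$P\equiv(x-z_1)^n+qx\bmod\fQ^2 .$$
Then $P(x+z_1)$ is Eisenstein, which gives irreducibility and (d).

By the Chinese remainder theorem, some admissible polynomial meets all the conditions so far and has coefficients $a_j^0$, $j\le n/2$, which are integral at $\fp$. For a suitable integer $W_1\le Z^{O(1)}$ and any $k'\ge0$, the conditions continue to hold if
\begin{equation}\label{eq:cosets}
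a_j\in a_j^0+W_1\fp^{-jk'}\cO_E\quad(j<n/2),\qquad a_{n/2}\in a^0_{n/2}+W_1\fp^{-nk'/2}\omega .
\end{equation}

\emph{Infinite places.} By \eqref{eq:rational} we have $Y\xi=z+O(Z^{O(1)}\eps)$ for some $z\in\C$ with $z^n=\Delta$, and so $|z|^2=\mu$. The matrix $z^{-1}Y\xi$ is unitary, with small eigenangles $\theta_1\le\dots\le\theta_n$. Replacing $\theta_j$ by $\theta_j+(2j-n-1)\eps$, we get $b^0_{v_0}\in\mathcal V(F_{v_0})$ with $\|Xb^0_{v_0}-\xi\|\ll\eps$, whose eigenvalues are at least $|z|\eps$ apart. At the other infinite places take $b_v^0\in\mathcal V(F_v)$ with equally spaced eigenvalues. Let $P_v$ be the characteristic polynomial of $b_v^0$.

If $\fa$ is a fractional ideal of $F$, then every box in $F\otimes\mathbb R$ with sides parallel to the axes, and volume at least a constant times $\Nm\fa$, meets every coset of $\fa$. This follows from the unit theorem and the finiteness of the class number. Put $r'=(\Nm\fp)^{k'}$ and let $c_1$ be a large constant. We may then choose $a_j$ in \eqref{eq:cosets} within $Z^{-c_1}$ of the corresponding coefficient of $P_v$ at every infinite $v\ne v_0$, and within $Z^{O(1)}r'^{-j}$ of any prescribed admissible value at $v_0$.

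We make these choices for $j=1,\dots,\lfloor n/2\rfloor$ in turn, starting at $v_0$ from the polynomial $P_{v_0}$. At step $j$ we choose $a_j$ close to the current $j$-th coefficient. We then make that coefficient equal to $a_j$ by adding
$$x^j(x-z)^{n-2j-1}\bigl(sx-\overline s\,z^{j+1}\overline z^{\,-j}\bigr)\quad(j<n/2),\qquad sx^j\quad(j=n/2),$$
with $|s|\le Z^{O(1)}r'^{-j}$. These corrections satisfy the linear relation \eqref{eq:admissible} and leave the earlier coefficients unchanged. The process ends with an admissible $P$ over $F$. Within distance $|z|\eps$ of the roots of $P_{v_0}$ we have
$$|P(x)-P_{v_0}(x)|\le Z^{O(1)}\sum_{1\le j\le n/2}r'^{-j}\eps^{\max\{n-2j-1,0\}}\le Z^{-c_1}\eps^n,$$
provided that $r'\ge Z^{c_2}\eps^{-\min\{n,3\}}$ with $c_2$ large. We take the least such $k'$.

By Rouch\'e's theorem, the discs of radii $|z|\eps/10$ and $|z|\eps/2$ about a root of $P_{v_0}$ each contain exactly one root of $P$. The roots of $P$ are permuted by $x\mapsto\mu/\overline x$, so each is fixed by this map and lies on $|x|^2=\mu$. Moving the eigenvalues of $b^0_{v_0}$ to these roots gives $b_{v_0}$, and (a) holds. The same argument gives $b_v$ at the other infinite places.

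\emph{The place $\fp$.} We claim that $h_\lambda\cong H$ over $E_\fp$ for some $\lambda\in M_{0,\fp}^\times$. This is clear if $\fp$ splits in $E$, so suppose it does not. Hermitian forms over $E_\fp$ are classified by their rank and their determinant modulo norms. If some place of $M_0$ above $\fp$ does not split in $M$, both determinant classes occur, by \eqref{eq:chars}. Otherwise $h_\lambda$ is hyperbolic and $n$ is even, and then $H$ is hyperbolic by \eqref{eq:standing}. This proves the claim.

Let $\varpi$ be a uniformiser of $F_\fp$. By \eqref{eq:admissible} and \eqref{eq:cosets}, the element $W^{O(1)}\varpi^{k'}x$ is integral, so it preserves every fractional ideal $\fa$ of the maximal order of $M_\fp$. The dual of $\fa$ under $h_\lambda$ is $\fa^\vee=(\lambda\mathfrak d\fa^*)^{-1}$, where $\mathfrak d$ is the different of $M/E$. We can choose $\fa$ such that all valuations of $\lambda\mathfrak d\fa\fa^*$ are $0$ or $1$, and then $\fa\subset\fa^\vee\subset\varpi^{-1}\fa$. Lattices with this property form finitely many $G(F_\fp)$-orbits \cite{Jac}. We may therefore choose the isometry $h_\lambda\cong H$ so that it carries $\fa$ to one of finitely many fixed lattices. Multiplication by $x$ then gives $b_\fp$, and (c) holds.
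\end{proof}

Next we pass from the local points to a global one.

\begin{lem}\label{lem:global}
The points $b_v$ in Lemma \ref{lem:local} may be chosen so that $(b_v)_v=g\beta_0g^{-1}$ for some $\beta_0\in\mathcal V(F)$ and $g\in G'(\A)$.
\end{lem}
\begin{proof}
Through $b_v$, the space $E_v^n$ is a free $M_v$-module of rank one. The form $H$ becomes $h_{\lambda_v}$ for some $\lambda_v\in M_{0,v}^\times$, which we may take to be a unit for almost all $v$. Modulo local norms from $E$, we have $\Nm_{M_0/F}(\lambda_v)=\det H/\det h_1$, and this lies in $F^\times$. By \eqref{eq:chars} and the product formula, $\chi_{M/M_0}$ is trivial on the idele $(\lambda_v)$. Hence some $\lambda\in M_0^\times$ agrees with every $\lambda_v$ up to a norm from $M_v^\times$. The Hasse principle for Hermitian forms gives $h_\lambda\cong H$. Multiplication by $x$ now yields $\beta_0\in\mathcal V(F)$ with $b_v=g_v\beta_0g_v^{-1}$ and $g_v\in G(F_v)$. At almost all places $\beta_0$ itself satisfies (b), and there we take $b_v=\beta_0$ and $g_v=1$. Thus $g\in G(\A)$.

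It remains to arrange that $\det g=1$. The subgroup $E^\times\Nm_{M/E}(\A_M^\times)\cO_{E,\fQ}^\times$ of $\A_E^\times$ belongs to an abelian extension of $E$ which is contained in $M$ and unramified at $\fQ$. By (d) this extension is trivial, so the subgroup is all of $\A_E^\times$. By Hilbert's Theorem 90 we may therefore write
$$\det g=(y/\overline y)\cdot\Nm_{M/E}(m/m^*)\cdot(o/\overline o),\qquad y\in E^\times,\ m\in\A_M^\times,\ o\in\cO_{E,\fQ}^\times .$$
The element $m/m^*$ lies in $G(\A)$ and centralises $\beta_0$, so the second factor is removed by multiplying $g$ on the right. The third is removed by multiplying $g$ on the left by an element of $K_\fq$, which preserves (b) because of (d). The first is removed by replacing $(g,\beta_0)$ with $(g\gamma^{-1},\gamma\beta_0\gamma^{-1})$, where $\gamma\in G(F)$ has determinant $y/\overline y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rational}]
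Apply Lemma \ref{lem:sa} to $g^{-1}$, with $J$ a multiple of $W^3$ lying between $Z^c$ and $Z^{O(1)}$, where $c$ is a large constant. We obtain $h\in G'(F)$ and $u=hg^{-1}$. Put
$$\gamma=Xh\beta_0h^{-1}\in G'(F),$$
so that $\gamma=Xu_vb_vu_v^{-1}$ at every place $v$.

At a finite place $v\ne\fp$ we have $\gamma=(Xu_vY)(Xb_v)u_v^{-1}$. The first factor is unitary, integral and congruent to $1$ modulo $W$, so all three factors lie in $K_v$. At $\fp$, the entries of $\gamma$ lie in $\fp^{-k_2}\cO_{E,\fp}$ with $(\Nm\fp)^{k_2}\le Z^{O(1)}\eps^{-\min\{n,3\}}$. This is at most $r$ if $C_2$ is large, and then $\gamma\in\Gamma_k$.

Finally, $b_{v_0}$ is within $Z^{O(1)}\eps$ of the scalar $z$, with an exponent independent of $c$. Conjugating it by $u_{v_0}$ therefore changes $Xb_{v_0}$ by at most $Z^{O(1)}\eps/J\le\eps$. By Lemma \ref{lem:local}(a) we conclude that $\|\gamma-\xi\|\ll\eps$.
\end{proof}

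\end{document}
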